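```latex
\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\bf On continuity of the integrated density of states of Schr\"odinger
operators in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the density of states of the Schr\"odinger operator in
${\mathbb R}^n$, $n=3,4$, has no atoms. The result holds for every bounded real
potential $V$ and for every stationary random potential with
${\mathbb E}\,|V(0)|^{n/2}<\infty$. A homogeneous magnetic field is admitted,
arbitrary for $n=3$ and degenerate for $n=4$. In particular, a three-dimensional
Schr\"odinger operator with a periodic potential $V\in L^{3/2}_{\rm loc}$ has no
eigenvalues in any homogeneous magnetic field, whether or not the flux is rational.
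\end{abstract}

\vskip 0.6cm

The subject of this paper is the continuity of the integrated density of states
(IDS) of the operator
\begin{equation}\label{0.1}
-\Delta+V(x),\qquad x\in{\mathbb R}^n .
\end{equation}
The IDS counts the energy levels per unit volume that lie below a given energy. A
jump of this function is a level whose degeneracy is proportional to the volume,
like a Landau level in the plane.

For a periodic potential, a jump of the IDS is the same thing as an eigenvalue of
\eqref{0.1}. Thomas \cite{Th} excluded eigenvalues by making the quasimomentum
complex (see the survey \cite{Ku}). The class $V\in L^{n/2}_{\rm loc}$, $n\geq3$,
was reached by Shen \cite{Sh}. Danilov \cite{D} obtained estimates for this class
in $L^2$-norms, which allowed him to add a periodic magnetic potential.

Less is known without periodicity. The IDS of an ergodic operator is continuous in
dimension one and on the lattice ${\mathbb Z}^n$ \cite{CS1,CS2,DS}. For random
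potentials with a sufficiently regular distribution, continuity follows from Wegner
estimates \cite{W,CHK}. Continuity for general ergodic potentials in
${\mathbb R}^n$, $n\geq2$, is Problem 14 in Simon's list \cite{S1}. Bourgain and
Klein \cite{BK} solved it for bounded potentials in dimensions $n\leq3$, where they
proved log-H\"older continuity. Klein and Tsang \cite{KT} added singularities of
class $L^p$, with $p>6$ for $n=3$. These proofs compare the order of vanishing given
by a dimension count with the exponent $4/3$ in quantitative unique continuation.
They require $4/3<n/(n-1)$, and by Meshkov's example \cite{M} the exponent $4/3$
cannot be lowered for complex potentials. We know of no earlier result for general
bounded potentials when $n\geq4$, or for $n=3$ in a homogeneous magnetic field.

Here we settle the case $n=4$. In both dimensions $n=3,4$ we also reach the critical
exponent $p=n/2$ and admit a magnetic field.

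Write $x=(x_1,x')\in{\mathbb R}\times{\mathbb R}^{n-1}$ and consider the operator
\begin{equation}\label{0.2}
\widehat H(A,V)=-\frac{\partial^2}{\partial x_1^2}
+\sum_{j=2}^n\Bigl(-i\frac{\partial}{\partial x_j}-A_j(x')\Bigr)^2+V(x),
\end{equation}
where $A_j\in L^\infty_{\rm loc}({\mathbb R}^{n-1};{\mathbb R})$ and
$V\in L^{n/2}_{\rm loc}({\mathbb R}^n;{\mathbb R})$. For $A\equiv0$ this is
\eqref{0.1}. A homogeneous magnetic field is given by a skew-symmetric matrix $B$.
If $\det B=0$, which is always so for $n=3$, we direct the $x_1$-axis along
${\rm Ker}\,B$ and obtain an operator \eqref{0.2} with linear $A$.

Let $Q_\ell=(-\ell/2,\ell/2)^n$, and let $\widehat H_\ell$ be the operator
\eqref{0.2} on $Q_\ell$ with the Dirichlet condition. It is defined by its quadratic
form on $H^1_0(Q_\ell)$ and has discrete spectrum. Denote by $N_\ell(E,\varepsilon)$
the number of its eigenvalues in $[E-\varepsilon,E+\varepsilon]$, counted with
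multiplicity, and put
$$
\omega_\ell(M)=\ell^{-n}\int_{Q_\ell}(|V(x)|-M)_+^{n/2}\,dx,\qquad M\geq0 .
$$

Our main result is as follows.

\begin{theorem}\label{th0.1}
Let $n=3$ or $n=4$, and suppose that
\begin{equation}\label{0.3}
\lim_{M\to\infty}\ \limsup_{\ell\to\infty}\ \omega_\ell(M)=0 .
\end{equation}
Then for every $E\in{\mathbb R}$
\begin{equation}\label{0.4}
\lim_{\varepsilon\to+0}\ \limsup_{\ell\to\infty}\ \ell^{-n}N_\ell(E,\varepsilon)=0 .
\end{equation}
If $|V-E|\leq M$ for some $M\geq1$, then there are numbers $C(M)$ and
$\varepsilon_0(M)>0$, depending only on $M$, such that for
$0<\varepsilon\leq\varepsilon_0(M)$ and $\ell\geq\varepsilon^{-2}$
\begin{equation}\label{0.5}
\ell^{-n}N_\ell(E,\varepsilon)\leq
\begin{cases}
C(M)\,\bigl(\ln\ln\frac1\varepsilon\bigr)^{-1/7}, & n=4,\\[1mm]
C(M)\,\bigl(\ln\frac1\varepsilon\bigr)^{-1/51}, & n=3 .
\end{cases}
\end{equation}
\end{theorem}

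The density of states is the vague limit of the eigenvalue counting measures of
$\widehat H_\ell$ divided by $\ell^n$, and the IDS is its distribution function.
By \eqref{0.4}, no such limit has an atom, even if it is taken along a subsequence.

\begin{corollary}\label{c0.1}
Let $n=3$ or $n=4$. Let $V$ be a real random field, ergodic with respect to the
translations of ${\mathbb R}^n$ or of a lattice, with
${\mathbb E}\int_{Q_1+y}|V|^{n/2}dx<\infty$ for all $y$. Then \eqref{0.4} holds
almost surely for all $E$. In particular, the IDS is continuous.
\end{corollary}

\begin{corollary}\label{c0.2}
Let $n=3$ or $n=4$, let $V\in L^{n/2}_{\rm loc}({\mathbb R}^n;{\mathbb R})$ be
periodic with an arbitrary period lattice, and let $B$ be a homogeneous magnetic
field with $\det B=0$. Then the operator $\widehat H(A,V)$ on $L^2({\mathbb R}^n)$
has no eigenvalues.
\end{corollary}

{\bf Remark 1.} The condition $\det B=0$ cannot be dropped. If $n=4$,
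$\det B\neq0$ and $V\equiv0$, then the spectrum consists of Landau levels and the
IDS is a step function. In Corollary \ref{c0.2} nothing is assumed about the
direction of the field or its fluxes through the faces of a period cell, so Floquet
theory is in general not available. We do not claim that the spectrum is absolutely
continuous.
\vskip 0.2cm

{\bf Remark 2.} The exponents in \eqref{0.5} are not optimized. For $n=3$ and
$A\equiv0$, the exponent $1/8$ of \cite{BK} is better. Our argument does not cover
$n\geq5$.
\vskip 0.2cm

The proof uses the method of Thomas in the form given to it in \cite{D}. There the
form of the operator at the quasimomentum $k+i\varkappa e$ is estimated from below
in the norm $\|\widehat L^{1/2}\phi\|$, where $\widehat L$ is the modulus of the
free operator. The potential is split into a bounded part and a part that is small
in the critical norm. On a period cell, $k$ can be chosen so that
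$\widehat L\geq c\varkappa$. On a large cube this gap disappears. We keep the scheme
of \cite{D} but require each inequality only on a subspace whose codimension is
small compared with the volume. This leads to three changes.

First, the Tomas--Stein inequality used in \cite{D} is replaced by an estimate of
Cwikel type \cite{Cw}, which we prove by the method of Rumin \cite{Ru} (see also
\cite{Fr}). Second, the analytic Fredholm theorem is replaced by the two-constants
theorem for a determinant. The idea of deriving continuity of the IDS from
subharmonicity is due to Craig and Simon \cite{CS1}. Third, we must deal with the
modes on which the free symbol is bounded. There are about $\varkappa^{n-4}$ of them
per unit volume, which is negligible for $n=3$ but not for $n=4$. For $n=4$ we use
the fact that $V$ is real. The imaginary part of the form then depends essentially
only on the frequencies of $V$ in $x_1$ that are of order $1/\varkappa$, and these
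cannot carry much of the $L^2$-norm of $V$ for many dyadic values of $\varkappa$.
Averaging over the large parameter is familiar from the Calder\'on problem \cite{HT}.

In Section 1, Theorem \ref{th0.1} and its corollaries are deduced from Theorems
\ref{th1.2} and \ref{th1.3} and Lemma \ref{l1.1}. These three statements are proved
in Sections 2, 3 and 4. From now on $n\in\{3,4\}$. The letters $C$ and $c$ denote
positive absolute constants, which may change from line to line. In particular, they
do not depend on $\ell$, $A$ or $V$. Scalar products are linear in the second
argument.

\section{Proof of Theorem \ref{th0.1}}

Condition \eqref{0.3} is preserved when $V$ is replaced by $V-E$. Hence we may
assume that $E=0$.

Fix $\ell\geq1$ and write $Q=Q_\ell=(-\ell/2,\ell/2)\times Q'$. Let $\widehat h$ be
the operator $\sum_{j\geq2}(-i\partial_j-A_j)^2$ on $L^2(Q')$ with the Dirichlet
condition. Denote by $\mu_j\geq0$, $j\in{\mathbb N}$, its eigenvalues and by
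$\varphi_j$ the corresponding orthonormal eigenfunctions. The functions
$$
f_\alpha(x)=\ell^{-1/2}e^{i\xi x_1}\varphi_j(x'),\qquad
\alpha=(\xi,j)\in\frac{2\pi}{\ell}{\mathbb Z}\times{\mathbb N},
$$
form an orthonormal basis in $L^2(Q)$. We write $\phi_\alpha=(f_\alpha,\phi)$, and
$\|\phi\|$ is the norm in $L^2(Q)$.

Let ${\mathcal H}$ be the space of functions in $H^1(Q)$ that are periodic in $x_1$
and vanish for $x'\in\partial Q'$. It is a Hilbert space with the norm
$$
\|\phi\|_G^2=\sum_\alpha G_\alpha|\phi_\alpha|^2,\qquad G_\alpha=1+\xi^2+\mu_j ,
$$
and it contains $H^1_0(Q)$. By the Sobolev and Rellich theorems, a function in
$L^{n/2}(Q)$ defines a compact form on ${\mathcal H}$. For $z\in{\mathbb C}$ put
$$
W(z;\psi,\phi)=\sum_\alpha\bigl((\xi+z)^2+\mu_j\bigr)\overline{\psi_\alpha}\,
\phi_\alpha+(\psi,V\phi),\qquad\psi,\phi\in{\mathcal H},
$$
and define the operator $\widehat T(z)$ on ${\mathcal H}$ by
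$(\psi,\widehat T(z)\phi)_G=W(z;\psi,\phi)$. Then $\widehat T(z)-\widehat I$ is
compact.

For $z=i\varkappa$, $\varkappa\geq1$, the free symbol is $a_\alpha+ib_\alpha$, where
$$
a_\alpha=\xi^2+\mu_j-\varkappa^2,\qquad b_\alpha=2\varkappa\xi .
$$
Following \cite{D}, we introduce the norm
$$
\|\phi\|_L^2=\sum_\alpha L_\alpha|\phi_\alpha|^2,\qquad
L_\alpha=1+|a_\alpha+ib_\alpha| .
$$
It is equivalent to $\|\cdot\|_G$, since
\begin{equation}\label{1.1}
G_\alpha\leq2\varkappa^2L_\alpha,\qquad L_\alpha\leq4\varkappa^2G_\alpha .
\end{equation}

We shall use parameters satisfying
\begin{equation}\label{1.2}
1\leq M_0\leq M_1,\quad 0<\delta\leq\frac1{20},\quad \tau\geq\frac{M_1}{\delta},
\quad J\in{\mathbb N},\quad\varkappa_1=2^J\tau ,
\end{equation}
and the notation
\begin{equation}\label{1.3}
\rho=\omega_\ell(M_0)+\delta^{-n/2}\omega_\ell(M_1)
+\tau^{n-4}\Bigl(M_0^2\,\delta+\frac{M_1^6}{\delta^6J}\Bigr).
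\end{equation}

\begin{theorem}\label{th1.1}
There are constants $c$ and $C$ such that, under conditions \eqref{1.2}, for all
$0<\varepsilon\leq c\,\varkappa_1^{-100}$ and $\ell\geq\varepsilon^{-2}$
$$
\ell^{-n}N_\ell(0,\varepsilon)\leq C\Bigl(\rho+
\frac{\varkappa_1^{50}}{\ln(1/\varepsilon)}\Bigr).
$$
\end{theorem}

Theorem \ref{th1.1} rests on the next three statements.

\begin{theorem}\label{th1.2}
Assume \eqref{1.2}, and let $\ell\geq\varkappa_1/\delta$. Then there are a number
$\varkappa\in[\tau,\varkappa_1]$ and a closed subspace
${\mathcal L}\subset{\mathcal H}$ of codimension at most $C\rho\,\ell^n$ such that
\begin{equation}\label{1.4}
\sup_{\psi\in{\mathcal H}:\ \|\psi\|_L\leq1}|W(i\varkappa;\psi,\phi)|\geq
5\delta\,\|\phi\|_L,\qquad\phi\in{\mathcal L}.
\end{equation}
\end{theorem}

\begin{theorem}\label{th1.3}
There are constants $c\in(0,1)$ and $C$ with the following property. Let
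$\varkappa\geq1$, $0<\sigma\leq1$, $\Gamma=\varkappa^2/\sigma$ and
$0<\eta\leq c\,\Gamma^{-10}$. Suppose that

{\rm (a)} $\|\widehat T(i\varkappa)\phi\|_G\geq\sig\,\|\phi\|_G$ on a closed
subspace of codimension at most $r$;

{\rm (b)} for each real $z\in[-2\varkappa,2\varkappa]$, we have
$\|\widehat T(z)\phi\|_G\leq\eta\,\|\phi\|_G$ on a subspace of dimension at least $d$.

\noindent Then
$$
d\leq r+\frac{C\,\Gamma^{10}\,\ell^n}{\ln(1/\eta)}\, .
$$
\end{theorem}

\begin{lemma}\label{l1.1}
Let $M_0\geq1$, $0<\varepsilon\leq1$, $\ell>2/\varepsilon$ and $z\in{\mathbb R}$.
Then the inequality
$$
\|\widehat T(z)\phi\|_G\leq15\,M_0^{1/2}\,(1+|z|)\,\varepsilon\,\|\phi\|_G
$$
holds on a subspace of ${\mathcal H}$ of dimension at least
$$
N_\ell(0,\varepsilon)-C\,\ell^n\Bigl(\omega_\ell(M_0)+
\frac{M_0^2}{\varepsilon\ell}\Bigr).
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th1.1}]
For small $c$ we have $\ell\geq\varepsilon^{-2}\geq\varkappa_1^2\geq
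\varkappa_1/\delta$ and $\ell>2/\varepsilon$. Take $\varkappa$ and ${\mathcal L}$
from Theorem \ref{th1.2}. By \eqref{1.1} and \eqref{1.4},
$$
\|\widehat T(i\varkappa)\phi\|_G\geq\frac{5\delta}{2\varkappa^2}\,\|\phi\|_G,
\qquad\phi\in{\mathcal L}.
$$
Thus condition (a) holds with $\sigma=\delta/\varkappa^2$ and $r=C\rho\,\ell^n$,
and $\Gamma=\varkappa^4/\delta\leq\varkappa_1^5$.

Put $\eta=\varepsilon^{1/2}$. If $c$ is small, then $\eta$ is admissible in Theorem
\ref{th1.3}, and for $|z|\leq2\varkappa$
$$
15\,M_0^{1/2}(1+|z|)\,\varepsilon\leq45\,\varkappa_1^2\,\varepsilon\leq\eta .
$$
So condition (b) holds with $d$ equal to the lower bound in Lemma \ref{l1.1}. It
remains to apply Theorem \ref{th1.3} and to note that
$M_0^2/(\varepsilon\ell)\leq\varkappa_1^2\,\varepsilon\leq
\varkappa_1^2/\ln(1/\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th0.1}]
Let $\theta>0$, and write $\omega(M)=\limsup_{\ell\to\infty}\omega_\ell(M)$. We
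choose the parameters one after another:

1) $M_0\geq1$ with $\omega(M_0)\leq\theta$;

2) $\delta\leq1/20$ with $M_0^2\delta\leq\theta$;

3) $M_1\geq M_0$ with $\delta^{-n/2}\omega(M_1)\leq\theta$, and $\tau=M_1/\delta$;

4) $J$ with $M_1^6\delta^{-6}J^{-1}\leq\theta$.

\noindent Since $\tau^{n-4}\leq1$, we get $\limsup_{\ell\to\infty}\rho\leq4\theta$.
The number $\varkappa_1$ is now fixed. By Theorem \ref{th1.1}, the left-hand side of
\eqref{0.4} is at most $4C\theta$. This proves \eqref{0.4}.

If $|V|\leq M$, take $M_0=M_1=M$, so that the first two terms in \eqref{1.3} vanish.
For $n=4$, let $J$ be the integer part of $\frac1{100}\ln\ln\frac1\varepsilon$, and
let $\delta=\frac1{20}J^{-1/7}$, $\tau=M/\delta$. Then, for small $\varepsilon$,
$$
\rho\leq C(M)\,J^{-1/7},\qquad
\varkappa_1^{50}\leq C(M)\,J^8\Bigl(\ln\frac1\varepsilon\Bigr)^{1/2}.
$$
For $n=3$, let $J=1$, $\delta=1/20$ and $\tau=(\ln\frac1\varepsilon)^{1/51}$. Then
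$\rho\leq C(M)/\tau$ and $\varkappa_1^{50}/\ln\frac1\varepsilon\leq C/\tau$. In both
cases the hypotheses of Theorem \ref{th1.1} hold for
$\varepsilon\leq\varepsilon_0(M)$, and \eqref{0.5} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c0.1}]
Let $K$ be a period cell of the lattice (of ${\mathbb Z}^n$, if the group is
${\mathbb R}^n$), and let $|K|$ be its volume. By the ergodic theorem, almost surely
$$
\lim_{\ell\to\infty}\omega_\ell(M)=|K|^{-1}\,{\mathbb E}\int_K(|V|-M)_+^{n/2}\,dx
\qquad\text{for all }M\in{\mathbb N}.
$$
The right-hand side tends to zero as $M\to\infty$, so \eqref{0.3} holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c0.2}]
Condition \eqref{0.3} clearly holds. Put $A=(0,A_2,\dots,A_n)$, a linear function of
$x$. The magnetic translations
$$
(\widehat U_y\phi)(x)=e^{i(A(y),x)}\phi(x-y),
$$
with $y$ in the period lattice $\Lambda$, are unitary and commute with
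$\widehat H(A,V)$.

Suppose that $E$ is an eigenvalue, and let $\widehat\Pi$ be its eigenprojection.
Choose a unit vector $f$, supported in one period cell, with
$\theta=\|\widehat\Pi f\|^2>0$. The functions $\widehat U_yf$ are orthonormal. Let
$m$ be the number of points of $\Lambda\cap Q_{\ell/4}$, so that $m/\ell^n$ has a
positive limit. The map
$$
\widehat Z:\ (c_y)\mapsto\sum_{y\in\Lambda\cap Q_{\ell/4}}c_y\,
\widehat U_y\widehat\Pi f
$$
is a contraction from ${\mathbb C}^m$ into the eigenspace.

Let $\chi(x)=\chi_0(x/\ell)$, where $\chi_0\in C_0^\infty(Q_1)$, $0\leq\chi_0\leq1$,
and $\chi_0=1$ on $Q_{1/2}$. For large $\ell$,
$$
{\rm Tr}\,\widehat Z^*\chi^2\widehat Z
=\sum_y\|\chi\,\widehat U_y\widehat\Pi f\|^2\geq\frac{\theta m}2 .
$$
Since $0\leq\widehat Z^*\chi^2\widehat Z\leq\widehat I$, at least $\theta m/4$
eigenvalues of this matrix are not less than $\theta/4$. Hence the eigenspace has a
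subspace of dimension at least $\theta m/4$ on which
$\|\chi u\|^2\geq\frac\theta4\|u\|^2$.

By the diamagnetic inequality, $V$ has zero form bound relative to
$\widehat H(A,0)$. Therefore $\|(\nabla-iA)u\|\leq{\rm const}\,\|u\|$ on the
eigenspace. For $u$ in the subspace just found, $\chi u$ belongs to the domain of
$\widehat H_\ell$, and
$$
\|(\widehat H_\ell-E)\chi u\|=\|2(\nabla\chi,(\nabla-iA)u)+u\,\Delta\chi\|
\leq C'\ell^{-1}\|\chi u\|
$$
with $C'$ independent of $\ell$. Thus $N_\ell(E,C'/\ell)\geq\theta m/4$ for all
large $\ell$, which contradicts \eqref{0.4}.
\end{proof}

\section{Proof of Theorem \ref{th1.2}}

For a nonnegative function $F$ of $\varkappa$ and for $t\geq1$, we write
$$
\langle F\rangle_t=\frac1t\int_t^{2t}F(\varkappa)\,d\varkappa .
$$

\begin{lemma}\label{l2.1}
For almost every $x\in Q$ and all $s\geq1$, $t\geq1$,
\begin{equation}\label{2.1}
\sum_{G_\alpha\leq s}|f_\alpha(x)|^2\leq Cs^{n/2}.
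\end{equation}
If $s\leq t^2$, then for each fixed $\xi$, and for each $\beta\geq t/\ell$,
\begin{gather}
\Bigl\langle\,\sum_{j:\ |a_{(\xi,j)}|\leq s}|\varphi_j(x')|^2\Bigr\rangle_t
\leq Cs\,t^{n-3},\label{2.2}\\
\Bigl\langle\,\sum_{|a_\alpha|\leq s,\ |b_\alpha|\leq\beta}|f_\alpha(x)|^2
\Bigr\rangle_t\leq Cs\beta\,t^{n-4}.\label{2.3}
\end{gather}
If $\ell\geq t$, then for all $s\geq1$
\begin{equation}\label{2.4}
\Bigl\langle\,\sum_{L_\alpha\leq s}|f_\alpha(x)|^2\Bigr\rangle_t\leq Cs^{n/2}.
\end{equation}
\end{lemma}

\begin{proof}
We use the diamagnetic inequality $|e^{-\widehat h/s}g|\leq e^{\Delta/s}|g|$, where
$\Delta$ is the Laplacian in ${\mathbb R}^{n-1}$ and $g$ is extended by zero (see,
e.g., \cite{BHL}). It shows that $e^{-\widehat h/s}$ maps $L^2$ into $L^\infty$ with
norm at most $Cs^{(n-1)/4}$. So $\|g\|_\infty\leq Cs^{(n-1)/4}\|g\|$ for every
linear combination $g$ of the $\varphi_j$ with $\mu_j\leq s$. Equivalently,
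\begin{equation}\label{2.5}
\sum_{\mu_j\leq s}|\varphi_j(x')|^2\leq Cs^{(n-1)/2}.
\end{equation}
There are at most $2\ell\sqrt s$ values of $\xi$ with $\xi^2\leq s$, and \eqref{2.1}
follows.

Let $s\leq t^2$. For fixed $\alpha$, the set of $\varkappa\in[t,2t]$ with
$|a_\alpha|\leq s$ has measure at most $s/t$, and it is empty unless
$\mu_j\leq5t^2$. Together with \eqref{2.5}, this gives \eqref{2.2}. If
$|b_\alpha|\leq\beta$ and $\varkappa\geq t$, then $|\xi|\leq\beta/(2t)$. There are
at most $2\beta\ell/t$ such values of $\xi$, so \eqref{2.2} implies \eqref{2.3}.

For $s\leq t^2$, estimate \eqref{2.4} follows from \eqref{2.3} with $\beta=s$,
because $s^2t^{n-4}\leq s^{n/2}$ for $n\leq4$. For $s>t^2$, the inequality
$L_\alpha\leq s$ implies $G_\alpha=1+a_\alpha+\varkappa^2\leq5s$, and we use
\eqref{2.1}.
\end{proof}

The next lemma takes the place of the bound for $\|{\mathcal W}\phi\|$ in
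\cite[Theorem 1.2]{D}. Its proof follows \cite{Ru,Fr}.

\begin{lemma}\label{l2.2}
Let $0\leq U\in L^{n/2}(Q)$ and $\delta>0$.

{\rm (i)} The inequality $(\phi,U\phi)\leq\delta\,\|\phi\|_G^2$ holds on a closed
subspace of ${\mathcal H}$ of codimension at most $C\delta^{-n/2}\int_QU^{n/2}dx$.

{\rm (ii)} For each $\varkappa\geq1$, the inequality
$(\phi,U\phi)\leq\delta\,\|\phi\|_L^2$ holds on a closed subspace of ${\mathcal H}$
of codimension at most $r(\varkappa)$, where $r$ is a measurable function such that
$$
\langle r\rangle_t\leq C\delta^{-n/2}\int_QU^{n/2}dx,\qquad1\leq t\leq\ell .
$$
\end{lemma}

\begin{proof}
Let $w_\alpha$ stand for $G_\alpha$ or $L_\alpha$, let $\|\cdot\|_w$ be the
corresponding norm, and put
$$
g(s,x)=\sum_{w_\alpha\leq s}w_\alpha^{-1}|f_\alpha(x)|^2 .
$$
This function increases with $s$ and vanishes for $s<1$. The form $(\phi,U\phi)$ is
compact with respect to $\|\cdot\|_w$. Let $\phi_1,\dots,\phi_m$ be its
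$w$-orthonormal eigenfunctions with eigenvalues greater than $\delta$. The required
inequality holds on their $w$-orthogonal complement, so we have to estimate $m$.

Let $\phi_i^{\leq s}$ and $\phi_i^{>s}$ be the parts of the expansion of $\phi_i$
with $w_\alpha\leq s$ and $w_\alpha>s$. By Bessel's inequality,
$\sum_i|\phi_i^{\leq s}(x)|^2\leq g(s,x)$. Hence
$$
\sum_i|\phi_i(x)|^2\leq2\sum_i|\phi_i^{>s}(x)|^2+2g(s,x).
$$
Average this over $s\in(0,4U(x)/\delta)$, multiply by $U(x)$ and integrate over $Q$.
Since $\int_0^\infty\|\phi_i^{>s}\|^2ds=\|\phi_i\|_w^2=1$, we obtain
$$
\delta m\leq\sum_i(\phi_i,U\phi_i)\leq\frac{\delta m}2
+2\int_QU(x)\,g(4U(x)/\delta,x)\,dx .
$$
Consequently,
\begin{equation}\label{2.6}
m\leq\frac4\delta\int_QU(x)\,g(4U(x)/\delta,x)\,dx .
\end{equation}
Now split the sum defining $g$ into the dyadic pieces $2^i\leq w_\alpha<2^{i+1}$.
For $w=G$, estimate \eqref{2.1} gives $g(s,x)\leq Cs^{n/2-1}$, and (i) follows. For
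$w=L$, estimate \eqref{2.4} gives $\langle g(s,x)\rangle_t\leq Cs^{n/2-1}$, and (ii)
follows with $r(\varkappa)$ equal to the right-hand side of \eqref{2.6}.
\end{proof}

Now assume \eqref{1.2} and $\ell\geq\varkappa_1/\delta$. Put $t_i=2^i\tau$, and
define the mean of a function $F$ over $[\tau,\varkappa_1]$ by
$$
\langle F\rangle=\frac1J\sum_{i=0}^{J-1}\langle F\rangle_{t_i}.
$$
Let $V^{(1)}=\max\{-M_1,\min\{V,M_1\}\}$ and $U_\nu=(|V|-M_\nu)_+$, $\nu=0,1$. Then
$$
|V|\leq M_0+U_0,\qquad|V-V^{(1)}|=U_1 .
$$
Set $R=M_1^2/\delta^2$, and note that $16M_0\leq R\leq\tau^2$. Let $\widehat P^+$
and $\widehat P^-$ be the orthogonal projections onto the spans of those $f_\alpha$
with $|a_\alpha|\leq R$ and $|b_\alpha|\leq R$ for which $\xi\geq0$ and $\xi<0$,
respectively. Define the finite rank operator
$$
\widehat X=\widehat P^+V^{(1)}\widehat P^-,
$$
and denote its Hilbert--Schmidt norm on $L^2(Q)$ by $\|\widehat X\|_{\rm HS}$.

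\begin{lemma}\label{l2.3}
We have
$\langle\|\widehat X\|_{\rm HS}^2\rangle\leq CR^2M_1^2\,\tau^{n-4}J^{-1}\ell^n$.
\end{lemma}

\begin{proof}
Expand $V^{(1)}(x)=\sum_pv_p(x')e^{ipx_1}$, $p\in\frac{2\pi}\ell{\mathbb Z}$. Then
\begin{equation}\label{2.7}
\sum_p\ell\int_{Q'}|v_p|^2dx'=\int_Q|V^{(1)}|^2dx\leq M_1^2\ell^n .
\end{equation}
Let $t=t_i$ and $\varkappa\in[t,2t]$. If $f_{(\xi,j)}$ is in the range of
$\widehat P^-$, then $-R/(2t)\leq\xi<0$. The $p$th term of $V^{(1)}f_{(\xi,j)}$ is
annihilated by $\widehat P^+$ unless $0\leq\xi+p\leq R/(2t)$. So only the pairs
$(p,\xi)$ with $0<p\leq R/t$ and $-p\leq\xi<0$ contribute. Terms with different $p$
are orthogonal, whence
$$
\|\widehat X\|_{\rm HS}^2\leq\sum_{0<p\leq R/t}\ \sum_{-p\leq\xi<0}\
\int_{Q'}|v_p(x')|^2\sum_{j:\ |a_{(\xi,j)}|\leq R}|\varphi_j(x')|^2\,dx' .
$$
The sum over $\xi$ has exactly $p\ell/(2\pi)$ terms. By \eqref{2.2},
$$
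\langle\|\widehat X\|_{\rm HS}^2\rangle_t\leq CR\,t^{n-4}
\sum_{0<p\leq R/t}pt\cdot\ell\int_{Q'}|v_p|^2dx' .
$$
We have $t_i^{n-4}\leq\tau^{n-4}$. For each fixed $p>0$, the numbers $pt_i$ form a
geometric progression, and those not exceeding $R$ have sum at most $2R$. Summing
over $i$ and using \eqref{2.7} completes the proof.
\end{proof}

We can now construct the subspace ${\mathcal L}$. Let $\widehat\Phi$ and
$\widehat S$ be the operators that are diagonal in the basis $\{f_\alpha\}$, with
the entries
$$
\Phi_\alpha=\frac{a_\alpha+ib_\alpha}{|a_\alpha+ib_\alpha|},\qquad
S_\alpha=\begin{cases}1,&\xi\geq0,\\-1,&\xi<0,\end{cases}
$$
where $\Phi_\alpha=1$ if the denominator vanishes. Both operators are unitary for
the norms $\|\cdot\|$ and $\|\cdot\|_L$. By Lemma \ref{l2.2}(ii), there are
subspaces ${\mathcal L}_0$ and ${\mathcal L}_1$ on which, respectively,
$$
(\phi,U_0\phi)\leq\tfrac12\|\phi\|_L^2,\qquad(\phi,U_1\phi)\leq\delta\|\phi\|_L^2 .
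$$
Put $\beta=160M_0\delta$. Let ${\mathcal L}$ consist of all $\phi\in{\mathcal H}$
satisfying the following conditions:

$(L_1)$ $\phi\in{\mathcal L}_0$ and $\widehat\Phi\phi\in{\mathcal L}_0$;

$(L_2)$ $\phi\in{\mathcal L}_1$ and $\widehat S\phi\in{\mathcal L}_1$;

$(L_3)$ $\phi_\alpha=0$ whenever $|a_\alpha|\leq16M_0$ and $|b_\alpha|\leq\beta$;

$(L_4)$ $\phi$ is orthogonal in $L^2(Q)$ to the eigenvectors of
$\widehat X^*\widehat X$ with eigenvalues greater than $\delta^2$.

\noindent Condition $(L_4)$ gives $\|\widehat X\phi\|\leq\delta\|\phi\|$ and has
codimension at most $\delta^{-2}\|\widehat X\|_{\rm HS}^2$. Use Lemma \ref{l2.2} for
$(L_1)$ and $(L_2)$, estimate \eqref{2.3} integrated over $Q$ for $(L_3)$, and Lemma
\ref{l2.3} for $(L_4)$. The four codimensions are then bounded by functions of
$\varkappa$ whose means are at most $C\ell^n$ times
$$
\omega_\ell(M_0),\qquad\delta^{-n/2}\omega_\ell(M_1),\qquad
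\tau^{n-4}M_0^2\delta,\qquad\tau^{n-4}M_1^6\delta^{-6}J^{-1},
$$
respectively. Hence there is a $\varkappa\in[\tau,\varkappa_1]$ for which
${\rm codim}\,{\mathcal L}\leq C\rho\,\ell^n$. We fix this $\varkappa$.

Let $\phi\in{\mathcal L}$ and $\|\phi\|_L=1$, so that $\|\phi\|\leq1$. Denote the
left-hand side of \eqref{1.4} by $\Theta$. We have to show that $\Theta\geq5\delta$.
Since $5\delta\leq1/4$, we may assume that $\Theta<1/4$.

First take $\psi=\widehat\Phi\phi$. By $(L_1)$ and the Cauchy--Schwarz inequality,
$|(\widehat\Phi\phi,V\phi)|\leq M_0\|\phi\|^2+\frac12$. Therefore
$$
\frac14>\Theta\geq\sum_\alpha|a_\alpha+ib_\alpha|\,|\phi_\alpha|^2
-M_0\|\phi\|^2-\frac12\geq\frac12-2M_0\|\phi\|^2,
$$
and so $\|\phi\|^2\geq1/(8M_0)$. By $(L_3)$, every $\alpha$ with
$|b_\alpha|\leq\beta$ and $\phi_\alpha\neq0$ has $L_\alpha>16M_0$. These indices
contribute at most $1/(16M_0)$ to $\|\phi\|^2$. It follows that
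\begin{equation}\label{2.8}
\sum_\alpha|b_\alpha|\,|\phi_\alpha|^2\geq\frac\beta{16M_0}=10\delta .
\end{equation}

Next take $\psi=\widehat S\phi$. Then
\begin{equation}\label{2.9}
\Theta\geq{\rm Im}\,W(i\varkappa;\widehat S\phi,\phi)
=\sum_\alpha|b_\alpha|\,|\phi_\alpha|^2+{\rm Im}\,(\widehat S\phi,V\phi).
\end{equation}
By $(L_2)$,
\begin{equation}\label{2.10}
|(\widehat S\phi,(V-V^{(1)})\phi)|\leq\delta .
\end{equation}
Let $\widehat P=\widehat P^++\widehat P^-$. We have $L_\alpha>R$ for every
$f_\alpha$ outside the range of $\widehat P$. Hence
$\|\phi-\widehat P\phi\|\leq R^{-1/2}$, and
\begin{equation}\label{2.11}
|(\widehat S\phi,V^{(1)}\phi)-(\widehat S\widehat P\phi,V^{(1)}\widehat P\phi)|
\leq2M_1R^{-1/2}=2\delta .
\end{equation}
Finally, $\widehat S\widehat P=\widehat P^+-\widehat P^-$. Since $V^{(1)}$ is real,
the numbers $(\widehat P^\pm\phi,V^{(1)}\widehat P^\pm\phi)$ are real, and the two
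cross terms $(\widehat P^\pm\phi,V^{(1)}\widehat P^\mp\phi)$ are complex conjugate.
By $(L_4)$,
\begin{equation}\label{2.12}
|{\rm Im}\,(\widehat S\widehat P\phi,V^{(1)}\widehat P\phi)|
=2\,|{\rm Im}\,(\phi,\widehat X\phi)|\leq2\delta .
\end{equation}
Estimates \eqref{2.8}--\eqref{2.12} give $\Theta\geq10\delta-5\delta=5\delta$.
Theorem \ref{th1.2} is proved.

\section{Proof of Theorem \ref{th1.3}}

In this section all operators act on the Hilbert space ${\mathcal H}$, and
$\|\cdot\|_{{\mathfrak S}_p}$ is the Schatten norm. We use the following standard
properties of the Fredholm determinant on trace class operators (see
\cite[Chapter 3]{S2}). It is multiplicative, it equals the product of the
eigenvalues, it is conjugated when the operator is replaced by its adjoint, and it
is holomorphic along holomorphic trace class families. We may assume that $d>r$.

Put $\widehat T_0=\widehat T(i\varkappa)$. Since $\widehat T_0-\widehat I$ is
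compact, $\widehat T_0$ has index zero. Hence
$\widehat T_0=\widehat{\mathcal U}\,|\widehat T_0|$ with a unitary operator
$\widehat{\mathcal U}$. By condition (a), the spectral subspace of $|\widehat T_0|$
for the interval $[0,\sigma)$ has dimension at most $r$. So the operator
$\widehat F=\widehat{\mathcal U}\,(\sigma-|\widehat T_0|)_+$ satisfies
\begin{equation}\label{3.1}
{\rm rank}\,\widehat F\leq r,\qquad
\|(\widehat T_0+\widehat F)^{-1}\|\leq\sigma^{-1}.
\end{equation}
Define
$$
\widehat Y(z)=-(\widehat T_0+\widehat F)^{-1}(\widehat T(z)-\widehat T_0).
$$
Then $\widehat Y(i\varkappa)=0$ and
\begin{equation}\label{3.2}
\widehat I-\widehat Y(z)=(\widehat T_0+\widehat F)^{-1}(\widehat T(z)+\widehat F).
\end{equation}

The difference $\widehat T(z)-\widehat T_0$ does not involve $V$. It is diagonal in
the basis $\{f_\alpha\}$, and for $|z|\leq2\varkappa$ its entries satisfy
$$
\frac{|2\xi(z-i\varkappa)+z^2+\varkappa^2|}{G_\alpha}\leq
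11\,\varkappa^2\,G_\alpha^{-1/2}.
$$
By \eqref{2.1}, at most $Cs^{n/2}\ell^n$ indices have $G_\alpha\leq s$. Since $n<5$,
this gives $\sum_\alpha G_\alpha^{-5/2}\leq C\ell^n$. Thus, for $|z|\leq2\varkappa$,
\begin{equation}\label{3.3}
\|\widehat Y(z)\|\leq11\,\Gamma,\qquad
\|\widehat Y(z)^5\|_{{\mathfrak S}_1}\leq\|\widehat Y(z)\|_{{\mathfrak S}_5}^5
\leq C\,\Gamma^5\ell^n .
\end{equation}
The function $\widehat Y(z)$ is a polynomial in $z$ with coefficients in
${\mathfrak S}_5$. Therefore
$$
D(z)=\det\bigl(\widehat I-\widehat Y(z)^5\bigr)
$$
is entire, and $D(i\varkappa)=1$.

Write $(\widehat I-\widehat Y^5)^*(\widehat I-\widehat Y^5)=\widehat I+\widehat Z$.
The operator $\widehat Z=\widehat Z(z)$ is self-adjoint, and
$\|\widehat Z\|_{{\mathfrak S}_1}\leq C\,\Gamma^{10}\ell^n$ by \eqref{3.3}. If
$\zeta_k\geq-1$ are its eigenvalues, then $|D(z)|^2=\prod_k(1+\zeta_k)$. Hence
\begin{equation}\label{3.4}
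\ln|D(z)|^2\leq C\,\Gamma^{10}\ell^n,\qquad|z|\leq2\varkappa .
\end{equation}

Now let $z\in[-2\varkappa,2\varkappa]$. Intersect the subspace from condition (b)
with ${\rm Ker}\,\widehat F$. The intersection has dimension at least $d-r$. We have
$\widehat I-\widehat Y^5=(\widehat I+\widehat Y+\dots+\widehat Y^4)
(\widehat I-\widehat Y)$, so by \eqref{3.1}--\eqref{3.3}, on this intersection
$$
\|(\widehat I-\widehat Y(z)^5)\phi\|_G\leq C\,\Gamma^4\sigma^{-1}\eta\,\|\phi\|_G
\leq C\,\Gamma^5\eta\,\|\phi\|_G\leq\eta^{1/2}\|\phi\|_G ,
$$
provided that the constant $c$ in the hypothesis on $\eta$ is small. By the min-max
principle, at least $d-r$ of the factors $1+\zeta_k$ do not exceed $\eta<1$. The
product of the remaining factors is at most
$\exp\|\widehat Z\|_{{\mathfrak S}_1}$. Therefore
\begin{equation}\label{3.5}
\ln|D(z)|^2\leq C\,\Gamma^{10}\ell^n-(d-r)\ln\frac1\eta\, ,\qquad
z\in[-2\varkappa,2\varkappa].
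\end{equation}

Apply the two-constants theorem (see \cite[Section 4.3]{Ra}) to the subharmonic
function $\ln|D|^2$ in the half-disc $\{|z|<2\varkappa,\ {\rm Im}\,z>0\}$. By
scaling, the harmonic measure of the diameter at the point $i\varkappa$ is an
absolute constant $c_0>0$. From \eqref{3.4} and \eqref{3.5} we get
$$
0=\ln|D(i\varkappa)|^2\leq C\,\Gamma^{10}\ell^n-c_0\,(d-r)\ln\frac1\eta\, .
$$
This proves Theorem \ref{th1.3}.

\section{Proof of Lemma \ref{l1.1}}

For $v,u\in H^1(Q)$, put
$$
w(v,u)=(\partial_1v,\partial_1u)+\sum_{j=2}^n
\bigl((-i\partial_j-A_j)v,(-i\partial_j-A_j)u\bigr)+(v,Vu).
$$
Since $z$ is real,
\begin{equation}\label{4.1}
W(z;\psi,\phi)=w(e^{izx_1}\psi,e^{izx_1}\phi),\qquad\psi,\phi\in{\mathcal H}.
\end{equation}
Let ${\mathcal E}\subset H^1_0(Q)$ be the spectral subspace of $\widehat H_\ell$ for
the interval $[-\varepsilon,\varepsilon]$. Then
\begin{equation}\label{4.2}
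|w(v,u)|\leq\varepsilon\,\|v\|\,\|u\|,\qquad v\in H^1_0(Q),\quad u\in{\mathcal E}.
\end{equation}

Let $\Sigma=\{x\in Q:\ |x_1|>\ell/2-1/\varepsilon\}$. This set has volume
$2\ell^{n-1}/\varepsilon$. Apply Lemma \ref{l2.2}(i) to the function $(|V|-M_0)_+$
and to the indicator function of $\Sigma$. We obtain a subspace
${\mathcal E}'\subseteq{\mathcal E}$ of codimension at most
$C\ell^n(\omega_\ell(M_0)+M_0^2/(\varepsilon\ell))$ on which
$$
\int_Q(|V|-M_0)_+|u|^2dx\leq\frac12\|u\|_G^2,\qquad
\int_\Sigma|u|^2dx\leq\frac1{24M_0}\|u\|_G^2 .
$$
For $u\in{\mathcal E}'$, the first inequality and \eqref{4.2} give
$$
\|u\|_G^2=w(u,u)-(u,Vu)+\|u\|^2\leq(\varepsilon+M_0+1)\|u\|^2+\frac12\|u\|_G^2 .
$$
Hence $\|u\|_G^2\leq6M_0\|u\|^2$, and the second inequality gives
$\int_\Sigma|u|^2dx\leq\frac14\|u\|^2$.

Put $\chi(x_1)=\min\{1,\varepsilon(\ell/2-|x_1|)\}$ and
$\phi=e^{-izx_1}\chi u\in{\mathcal H}$. Since $\chi=1$ outside $\Sigma$, we have
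$\|\phi\|\geq\frac12\|u\|$. So the map $u\mapsto\phi$ is injective on
${\mathcal E}'$, and
\begin{equation}\label{4.3}
\|u\|_G\leq2\,(6M_0)^{1/2}\,\|\phi\|_G .
\end{equation}

Let $\psi\in{\mathcal H}$ and $v=e^{izx_1}\psi$. Then $\chi v\in H^1_0(Q)$ and
$\|\partial_1v\|\leq(1+|z|)\|\psi\|_G$. By \eqref{4.1},
$$
W(z;\psi,\phi)=w(v,\chi u)=w(\chi v,u)+
\int_Q\chi'\,(u\,\partial_1\overline v-\overline v\,\partial_1u)\,dx .
$$
Using \eqref{4.2}, the bound $|\chi'|\leq\varepsilon$, and \eqref{4.3}, we conclude
that
$$
|W(z;\psi,\phi)|\leq3\varepsilon\,(1+|z|)\,\|\psi\|_G\,\|u\|_G
\leq15\,M_0^{1/2}(1+|z|)\,\varepsilon\,\|\psi\|_G\,\|\phi\|_G .
$$
Thus the required inequality holds on the image of ${\mathcal E}'$. This completes
the proof of Lemma \ref{l1.1}, and with it the proof of Theorem \ref{th0.1}.

\providecommand{\sig}{\sigma}
\end{document}
```

*Erratum: in Theorem 1.3(a), `\sig` should read `\sigma`, so that condition (a) is $\|\widehat T(i\varkappa)\phi\|_G\ge\sigma\|\phi\|_G$.*
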